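\documentclass{amsart}
\usepackage{amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\err}{\mathbf{err}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thrm}[lem]{Theorem}
\newtheorem{propn}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[lem]{Remark}
\numberwithin{equation}{section}

\title{Creation of soliton-like waves from radiation\\ for non-integrable KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study generalized Korteweg-de Vries equations on \(\R\) whose nonlinearity is quadratic at leading order. For every such equation that is not the integrable Gardner equation near \(u=0\), we construct arbitrarily small solutions that are pure radiation as \(t\to-\infty\) and contain a non-decaying wave moving to the right as \(t\to+\infty\). Thus radiation can create soliton-like waves, and there is no scattering operator on the class of pure radiation. We give an explicit sufficient condition for creation: the positivity of a five-wave functional of the incoming profile, which changes sign when the profile is reflected. The proof combines the Gardner transformation with a monotonicity formula for the energy that needs no relation between amplitude and length scale.
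\end{abstract}

\maketitle

\section{Introduction}

This article concerns the behavior at both ends of time of small real solutions to
\begin{equation}\label{gkdv}
u_t+u_{xxx}+(f(u))_x=0,\qquad u\colon\R\times\R\to\R,
\end{equation}
where \(f\) is smooth, \(f(0)=f'(0)=0\) and \(f''(0)\neq0\). After multiplying \(u\) by a constant we may write
\[
f(u)=3u^2+g(u),\qquad g(u)=\beta u^3+h(u),\qquad h(u)=O(u^4).
\]
When \(h=0\) this is the completely integrable Gardner equation, which includes the KdV.

If the quadratic term is absent, small localized solutions are well understood. The asymptotics of Deift and Zhou \cite{DZ93} for the mKdV can be obtained for small data without inverse scattering, by the work of Hayashi and Naumkin \cite{HN99}, Harrop-Griffiths \cite{HG} and Germain, Pusateri and Rousset \cite{GPR}. They persist under short-range perturbations \cite{HG}. See also Chen, Liu and Tian \cite{CLT}, who use the perturbation theory of \cite{DZ02}, and Segata \cite{Se}. Such solutions are radiation in both time directions. Wave operators for KdV-type equations were constructed in \cite{Co,HN06,HG}.

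The quadratic case is the one that occurs generically in long wave limits, for instance for water waves in finite depth \cite{HGIT}. Here arbitrarily small localized data can produce solitons. Ifrim, Koch and Tataru \cite{IKT} proved linear decay for the KdV up to the time at which solitons may appear. Beyond that time the known descriptions \cite{AS,ES,DVZ} use inverse scattering, which also shows that a localized KdV solution has the same solitons in the past and in the future. To extend the mKdV theory to \eqref{gkdv}, one would first like to know whether this survives perturbation. Does a solution that is pure radiation in the past remain radiation in the future?

The opposite conversion is known to occur. Collisions of solitons emit radiation in non-integrable equations, by Martel and Merle \cite{MM11} and Mu\~noz \cite{Mu}; see \cite{Two} for recent progress. For the mass-critical equation, where the soliton is unstable, there is a solution that scatters in only one time direction \cite{Crit}. We are not aware of an earlier example of radiation producing a non-decaying wave in a regime, such as that of small solutions to \eqref{gkdv}, where solitons are stable. We show that this happens for every non-integrable equation \eqref{gkdv}.

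Let \(\D\) be the space of real functions \(a\) with \(\hat a\in C_0^\infty(\R\setminus\{0\})\). For \(a\in\D\) we write
\[
v=S(t)a=e^{-t\partial_x^3}a,\qquad V=\partial_x^{-1}v .
\]
The wave \(v\) arrives from the right and leaves to the left. Because of the quadratic term in \eqref{gkdv}, a dispersed wave train with profile \(a\) is accompanied by a non-oscillating depression whose integral is \(-\|V\|_{L^2}^2\). For the Gardner equation the outgoing train has the same spectral density as the incoming one, and so carries the same depression. If \(h\neq0\), resonant interactions of five or more waves change the spectral density, as in the formal theory of Zakharov and Schulman \cite{ZS}. To first order they change \(\|V\|_{L^2}^2\) by
\begin{equation}\label{I}
\I(a)=-2\iint_{\R^2}V\,h(v)\,dx\,dt .
\end{equation}
This integral converges absolutely, since \(v,V=O(\langle t\rangle^{-\frac12})\). As \(\int u\) is conserved, a long wave with integral about \(\I(a)\) must stay behind. If it is positive we expect it to become a soliton.

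We justify this for short waves, of wavelength \(\eps\ll1\). Throughout, \(\varphi\) is a fixed smooth nondecreasing function with \(\varphi=0\) on \((-\infty,-1]\), \(\varphi=1\) on \([0,\infty)\) and \(|\varphi'''|^2\lesssim\varphi'\). We write \(u_+=\max\{u,0\}\).

\begin{thrm}\label{main}
There exists \(\delta>0\), depending only on \(f\), with the following property. Let \(a\in\D\) satisfy
\begin{equation}\label{adm}
\|a\|_{L^2}\|a'\|_{L^2}<\delta^2.
\end{equation}
For all sufficiently small \(\eps>0\) there is a solution \(u\in C(\R;H^4)\) to \eqref{gkdv}, with \(|u|\leq\delta\) and \(\|u(t)\|_{L^2}=\eps^{\frac12}\|a\|_{L^2}\), such that the following hold.

I) Radiation in the past. Let \(\xi=(x/3|t|)^{\frac12}\). As \(t\to-\infty\),
\begin{equation}\label{past}
u(\eps^3t,\eps x)=\frac{\mathbf 1_{x>0}}{(3\pi|t|\xi)^{\frac12}}\Re\Big(\hat a(\xi)\,e^{2i|t|\xi^3-\frac{i\pi}4+\frac{i\eps^2}{4\pi}(\beta-2\eps^2\xi^{-2})|\hat a(\xi)|^2\log|t|}\Big)+\err,
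\end{equation}
where \(\|\err\|_{L^2}\lesssim|t|^{-\frac12}\) and \(\|\err\|_{L^\infty}\lesssim|t|^{-\frac9{10}}\).

II) The emitted long wave. As \(\eps\to0\),
\begin{equation}\label{emit}
\int\varphi(\eps^{\frac{26}5}x)\,u(\eps^{-\frac{17}5},x)\,dx=\eps^5\big(\I(a)+o(1)\big).
\end{equation}

III) Non-decay in the future. If \(\I(a)>0\), then there is a speed \(b=b(a,\eps)>0\) such that
\begin{equation}\label{future}
\liminf_{t\to+\infty}\int_{x\geq bt}u_+^3(t,x)\,dx>0.
\end{equation}
In particular, the \(L^2\) and \(L^\infty\) norms of \(u(t)\) on \(\{x\geq bt\}\) are bounded away from zero for large \(t\).
\end{thrm}

Our second result shows that the hypothesis of Part III can be met unless the equation is integrable.

\begin{thrm}\label{fivewave}
We have \(\I(a(-\,\cdot))=-\I(a)\). If \(f\) is not a cubic polynomial in any neighborhood of \(0\), then for every \(\delta>0\) there is \(a\in\D\) satisfying \eqref{adm} with \(\I(a)>0\). If moreover \(f\) is real analytic, then \(\I\neq0\) on a dense subset of the profiles satisfying \eqref{adm}.
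\end{thrm}

So for analytic non-integrable \(f\) and a typical profile \(a\), Part III applies to exactly one of \(a\) and its mirror image. The two theorems give the following.

\begin{cor}
Suppose \(f\) is not a cubic polynomial in any neighborhood of \(0\). Then \eqref{gkdv} has solutions, arbitrarily small in \(L^\infty(\R;L^2\cap L^\infty)\), such that
\[
\|u(t)\|_{L^\infty}=O(|t|^{-\frac12})\quad\text{as }t\to-\infty,\qquad\liminf_{t\to+\infty}\|u(t)\|_{L^\infty}>0 .
\]
\end{cor}

\begin{rk}
The symmetry \(u(t,x)\mapsto u(-t,-x)\) gives solutions in which a non-decaying wave is completely destroyed by radiation.
\end{rk}

\begin{rk}
By a soliton-like wave we mean exactly \eqref{future}: a part of the solution that does not decay and moves in the direction opposite to all linear waves. We do not prove that it converges to an exact solitary wave. Formally, \eqref{emit} and the KdV approximation predict one soliton of speed about \(\eps^{10}\I(a)^2\). We make no claim about the future when \(\I(a)\leq0\).
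\end{rk}

\begin{rk}
Our solutions are \(O(\eps^{\frac12-\sigma})\) in \(H^\sigma\) for \(0\leq\sigma\leq1\), uniformly in time. Hence they are small in \(H^\sigma\) for \(\sigma<\frac12\), but need not be small in \(H^1\).
\end{rk}

We end the introduction with a sketch of the proof. The rescaled function \(u(\eps^3t,\eps x)\) solves
\begin{equation}\label{resc}
u_t+u_{xxx}+\lambda(f(u))_x=0,\qquad\lambda=\eps^2 .
\end{equation}
In \S\ref{s:past} we solve \eqref{resc} from \(t=-\infty\) around an approximate solution, in the tradition of Ozawa \cite{Oz}. The quadratic term decays too slowly for a direct energy estimate. We remove it with the Gardner transformation \cite{MGK}, taking its parameter to be \(|t|^{-\frac12}\). Miura maps with a parameter were used for KdV estimates by Buckmaster and Koch \cite{BK}. In \S\ref{s:emit} we use the same transformation, with a fixed parameter, to follow the solution through the interaction and prove \eqref{emit}.

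The soliton should only form at times of order \(\eps^{-15}\). This is long after our control of the radiation ends. We bridge the gap with the following criterion, proved in \S\ref{s:future}, which requires no decay on the left.

\begin{thrm}\label{crit}
There exist \(\delta,C_0>0\), depending only on \(f\), with the following property. Let \(u\in C([0,\infty);H^4)\) solve \eqref{gkdv} with \(|u|\leq\delta\). Suppose that
\begin{equation}\label{tail}
\|u(t)\|_{H^1(x>R)}=O(R^{-\frac23})\quad\text{as }R\to\infty,\text{ locally uniformly in }t .
\end{equation}
If \(\int\varphi(x/L_0)u(0,x)\,dx\geq C_0L_0^{-1}\) for some \(L_0>0\), then \eqref{future} holds for some \(b>0\).
\end{thrm}

The proof uses the local conservation laws for \(u\), \(u^2\) and the energy, in the spirit of Kato \cite{Ka}, Martel and Merle \cite{MM01}, Tao \cite{Tao} and Mu\~noz and Ponce \cite{MP}. The usual monotonicity of the energy requires the solution to be small compared with the speed of the weight. That is not available here. We show instead that the energy flux is positive modulo an exact derivative, at every length scale. Finally, Theorem \ref{fivewave} is proved in \S\ref{s:five}.

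\section{Notation and definitions}

We use \(\hat a(\xi)=\int a(x)e^{-ix\xi}\,dx\) and set \(F(u)=\int_0^uf\). We choose \(\delta<1\) so small that
\[
f(u)\geq2u^2,\qquad F(u)\leq2u_+^3,\qquad2|uf(u)-F(u)|\leq u^2\qquad\text{for }|u|\leq\delta .
\]
It is decreased once more in Lemma \ref{mono}. Since our solutions satisfy \(|u|\leq\delta\), we may alter \(f\) outside \([-1,1]\) so that it has compact support. By Kato \cite{Ka}, the equation \eqref{resc} is then globally well-posed in \(H^k\) for \(k\geq2\). It conserves \(\int u^2\) and \(\int\frac12u_x^2-\lambda F(u)\).

We recall the Strichartz estimate \cite{KPV}
\begin{equation}\label{str}
\|S(t)u_0\|_{L^6_tL^\infty_x}\lesssim\|u_0\|_{L^2}.
\end{equation}
For \(a\in\D\), all \(x\)-derivatives of \(V\) are \(O(\langle t\rangle^{-\frac12})\). They are \(O((|t|+|x|)^{-N})\) for every \(N\) outside a cone \(c\leq-x/t\leq C\). For \(t<0<x\) we write
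\[
s=|t|,\qquad\xi=(x/3s)^{\frac12},\qquad\Theta=2s\xi^3,\qquad B(\xi)=(12\pi\xi)^{-\frac12}e^{-\frac{i\pi}4}\hat a(\xi),
\]
so that \(\Theta_x=\xi\) and \(\Theta_t=\xi^3\). Functions of \(\xi\) are extended by zero to \(x\leq0\). By stationary phase, for every \(k\),
\begin{equation}\label{sp}
v=2\Re\big(s^{-\frac12}Be^{i\Theta}\big)+O_{H^k}(s^{-1}),\qquad V=2\Re\big(s^{-\frac12}(i\xi)^{-1}Be^{i\Theta}\big)+O_{H^k}(s^{-1}).
\end{equation}

For solutions of \eqref{resc} and a weight \(\psi(t,x)\) we have
\begin{align}
\frac d{dt}\int\psi u&=\int(\psi_t+\psi_{xxx})u+\lambda\psi_xf(u),\label{meanlaw}\\
\frac d{dt}\int\psi u^2&=\int(\psi_t+\psi_{xxx})u^2-\psi_x\big(3u_x^2-2\lambda(uf(u)-F(u))\big).\label{masslaw}
\end{align}
Let \(\Psi(r)=e^r/(1+e^r)\), so that \(|\Psi''|,|\Psi'''|\leq\Psi'\leq\Psi\). If \(|u|\leq\delta\) and \(\lambda\leq1\), then \eqref{masslaw} gives, for every \(X\),
\begin{equation}\label{kato}
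\frac d{dt}\int\Psi(x-X-2t)u^2\,dx\leq0 .
\end{equation}

For \(0<\kappa\leq1\) let \(K=K_\kappa=(\partial_x+\kappa)^{-1}\), which is convolution with \(e^{-\kappa x}\mathbf 1_{x>0}\). Then
\[
\|K\|_{L^p\to L^p}\leq\kappa^{-1},\qquad\|K\|_{L^1\to L^2}\leq\kappa^{-\frac12},\qquad\|\partial_xK\|_{L^p\to L^p}\leq2 .
\]
The Gardner transformation is
\[
M(w)=w_x+\kappa w-\lambda w^2 .
\]
We let \([w]\) denote either \(\lambda\kappa^{-1}\|w\|_{L^\infty}\) or \(\lambda\kappa^{-\frac12}\|w\|_{L^2}\). The first choice is used in \S\ref{s:past} and the second in \S\ref{s:emit}.

\begin{lem}\label{gardner}
If \(u\in H^k\), \(k\geq1\), and \([Ku]\leq\frac18\), then there is a unique \(w\in H^{k+1}\) with \([w]\leq\frac14\) and \(M(w)=u\). It satisfies \([w]\leq\frac43[Ku]\) and depends smoothly on \((u,\kappa)\). Further, if \([w_1],[w_2]\leq\frac14\) then
\[
\|w_1-w_2\|_{L^2}\leq2\|K(M(w_1)-M(w_2))\|_{L^2}.
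\]
\end{lem}

\begin{proof}
The equation is \(w=Ku+\lambda K(w^2)\). For either choice of norm,
\[
[\lambda K(wz)]\leq[w][z],\qquad\|\lambda K(wz)\|_{L^2}\leq[w]\|z\|_{L^2}.
\]
So the right-hand side is a contraction with constant \(\frac12\), in the \(L^2\) metric, on \(\{[w]\leq\frac14\}\). Regularity follows from the equation, and smooth dependence from the implicit function theorem.
\end{proof}

Let \(\kappa\) depend on \(t\), let \(u=M(w)\), and put
\[
G=w_t+w_{xxx}+(N(w))_x,\qquad N(w)=3\lambda\kappa w^2-2\lambda^2w^3 .
\]
The identity of \cite{MGK} reads \(u_t+u_{xxx}+6\lambda uu_x=(\partial_x+\kappa-2\lambda w)G+\kappa'w\). Hence if \(u_t+u_{xxx}+\lambda(f(u))_x=\mathcal R\), then
\begin{equation}\label{G}
G=-\lambda g(u)+\lambda\kappa Kg(u)+2\lambda K(wG)+K(\mathcal R-\kappa'w).
\end{equation}

In \S\S\ref{s:past}--\ref{s:emit} the letter \(u\) denotes a solution of \eqref{resc}. There \(a\) is fixed, \(\lambda\) is small, and constants depend on \(a\) and \(f\) but not on \(\lambda\). We set
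\begin{equation}\label{params}
\ell=\log\tfrac1\lambda,\qquad t_*=-\lambda^{-2},\qquad L=\lambda^{-\frac{31}{10}},\qquad T=\lambda^{-\frac{16}5},\qquad\phi(x)=\varphi(x/L).
\end{equation}

\section{The incoming wave}\label{s:past}

\subsection{An approximate solution}
Let \(s\geq2\). A \emph{term of type} \((n,m)\), where \(n\in\Z\), \(m\geq\frac{|n|}2\) and \(m-\frac n2\in\Z\), is a function \(Ae^{in\Theta}\) such that \(A\) is supported where \(\xi\in\operatorname{supp}\hat a\) and
\[
|\partial_{t,x}^\alpha A|\lesssim_\alpha s^{-m-|\alpha|}\log^{C_\alpha}s\qquad\text{for all }\alpha.
\]
Types add under multiplication. If \(n\neq0\), a term of type \((n,m)\) is the \(x\)-derivative of a term of the same type, plus a term of type \((n,m+1)\). So its integral is \(O(s^{-N})\) for all \(N\), and
\begin{equation}\label{osc}
\|K(Ae^{in\Theta})\|_{L^\infty}+s^{-\frac12}\|K(Ae^{in\Theta})\|_{H^k}\lesssim s^{-m}\log^Cs\qquad(n\neq0,\ \kappa\geq s^{-1}).
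\end{equation}
For a term of type \((n,m)\) we have, up to a term of type \((n,m+2)\),
\begin{equation}\label{wkb}
(\partial_t+\partial_x^3)(Ae^{in\Theta})=\Big(i(n-n^3)\xi^3A+A_t-3n^2\xi^2A_x-\frac{n^2}{2s}A\Big)e^{in\Theta}.
\end{equation}
Define
\[
A_1=s^{-\frac12}B\,e^{i\lambda(3\beta\xi-6\lambda\xi^{-1})|B|^2\log s},\qquad A_0=-\frac{2\lambda|A_1|^2}{\xi^2},\qquad A_2=\frac{\lambda A_1^2}{\xi^2},\qquad W=2\Re\Big(\frac{A_1}{i\xi}e^{i\Theta}\Big).
\]

\begin{lem}\label{app}
There is a sum \(Z\) of terms of types \((3,\frac32)\), \((2,2)\) and \((4,2)\) such that
\[
U=A_0+2\Re\big(A_1e^{i\Theta}+A_2e^{2i\Theta}+\lambda Z\big)
\]
has the following property. The residual \(\mathcal R=U_t+U_{xxx}+\lambda(f(U))_x\) satisfies, for \(\kappa=s^{-\frac12}\) and every \(k\),
\begin{equation}\label{res}
\|K\mathcal R\|_{W^{k,\infty}}+s^{-\frac12}\|K\mathcal R\|_{H^k}\lesssim s^{-\frac52}\log^Cs .
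\end{equation}
\end{lem}

\begin{proof}
Replace \(f\) by its Taylor polynomial of degree four. The error in \(\mathcal R\) is \(\partial_xO(U^5)\), which satisfies \eqref{res}. What remains is a finite sum of terms. Up to conjugation, the types with \(m\leq2\) that occur are
\[
(2,1),\quad(0,2),\quad(1,\tfrac32),\quad(3,\tfrac32),\quad(2,2),\quad(4,2).
\]
By \eqref{wkb}, the amplitudes of the first three are
\begin{gather*}
-6i\xi^3A_2+6i\lambda\xi A_1^2,\qquad\partial_tA_0+6\lambda\partial_x|A_1|^2,\\
\Big(\partial_t-3\xi^2\partial_x-\frac1{2s}\Big)A_1+i\lambda\xi\big(6A_0A_1+6A_2\overline A_1+3\beta|A_1|^2A_1\big).
\end{gather*}
They all vanish, because \((\partial_t-3\xi^2\partial_x)\xi=0\) and \(\partial_t(s^{-1}q(\xi))=\partial_x(3\xi^2s^{-1}q(\xi))\) for any function \(q\).

The other three amplitudes have a factor \(\lambda\), and for them \(n-n^3\neq0\). We cancel them successively, in the order listed, by dividing by \(i(n-n^3)\xi^3\). This defines \(Z\). Each correction changes only terms with larger \(m\), apart from the one that it cancels.

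Every remaining term has either \(n\neq0\) and \(m\geq\frac52\), or \(n=0\) and \(m\geq3\). We use \eqref{osc} in the first case and \(\|K\|\leq s^{\frac12}\) in the second.
\end{proof}

All \(x\)-derivatives of \(U\) and \(W\) are \(O(s^{-\frac12})\) in \(L^\infty\) and \(O(1)\) in \(L^2\). The non-oscillating part of \(-\lambda W^2\) is exactly \(A_0\). Therefore
\begin{equation}\label{UW}
U-W_x+\lambda W^2=\big(\text{terms of type }(\pm1,\tfrac32)\big)+\lambda\big(\text{terms with }n\neq0,\ m\geq1\big).
\end{equation}
Changing variables from \(x\) to \(\xi\), and using \eqref{sp}, we also obtain
\begin{gather}
\int W^2=\|V\|_{L^2}^2+O(s^{-1}),\qquad\int U=-\lambda\|V\|_{L^2}^2+O(s^{-1}),\label{means}\\
\|U-v\|_{H^k}+\|W-V\|_{H^k}\lesssim\lambda\log s+s^{-1}.\label{Uv}
\end{gather}
Here \(\|V\|_{L^2}\) does not depend on \(t\).

\subsection{Energy estimates}

\begin{propn}\label{wave}
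There is a constant \(s_0\) such that, for all small \(\lambda\), the equation \eqref{resc} has a solution \(u\in C(\R;H^4)\) with \(|u|\leq\delta\), \(\|u\|_{L^2}=\|a\|_{L^2}\) and
\begin{equation}\label{diff}
\|u-U\|_{H^4}+\|K_{s^{-1/2}}(u-U)\|_{L^2}\lesssim s^{-1}\log^Cs,\qquad t=-s\leq-s_0 .
\end{equation}
\end{propn}

\begin{proof}
Take \(\kappa=s^{-\frac12}\), so that \(\kappa'/\kappa=\frac1{2s}\). We work with the algebra \(\mathcal A^k=W^{k,\infty}+H^k\), \(k\geq2\). By the Leibniz rule and one integration by parts,
\begin{equation}\label{comm}
\|qz\|_{H^k}\lesssim\|q\|_{\mathcal A^k}\|z\|_{H^k},\qquad\Big|\int\partial_x^jz\,\partial_x^j(qz_x)\Big|\lesssim\|q\|_{\mathcal A^k}\|z\|_{H^k}^2\quad(j\leq k).
\end{equation}

\emph{A. The approximate solution.} By \eqref{UW} we have \(U=W_x+O(s^{-1})\). So \(\|KU\|_{L^\infty}\lesssim s^{-\frac12}\) and \([KU]\lesssim\lambda\). Lemma \ref{gardner} gives \(U=M(\tilde w)\) with \(\|\tilde w\|_{L^\infty}\lesssim s^{-\frac12}\). By the equation \(M(\tilde w)=U\), all \(x\)-derivatives of \(\tilde w\) obey the same bound.

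Let \(\tilde G\) be the function in \eqref{G} that corresponds to \(\tilde w\). In \(W^{4,\infty}\), the functions \(g(U)\), \(K\mathcal R\) and \(\kappa'K\tilde w\) are \(O(s^{-\frac32})\), and the operator \(2\lambda K\tilde w\) has norm \(O(\lambda)\). Hence \(\|\tilde G\|_{W^{4,\infty}}\lesssim s^{-\frac32}\).

\emph{B. The difference.} Let \(u\) be the smooth solution of \eqref{resc} with \(u(-n)=U(-n)\), where \(n>s_0\). Suppose that on an interval \([-n,t_1]\subset[-n,-s_0]\) we have \(u=M(w)\), and that \(y=w-\tilde w\) satisfies the bootstrap assumption
\[
\|y\|_{H^5}\leq s^{-\frac12}.
\]
Then \([Ku]\lesssim\lambda\), so the representation \(u=M(w)\) continues past \(t_1\). The difference \(z=u-U\) is
\begin{equation}\label{zy}
z=y_x+(\kappa-\lambda(w+\tilde w))y .
\end{equation}
Thus \(\|z\|_{H^4}+\|Kz\|_{L^2}\lesssim\|y\|_{H^5}\) and \(\|w\|_{\mathcal A^5}+\|u\|_{\mathcal A^4}\lesssim s^{-\frac12}\).

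Set \(d=g(u)-g(U)\) and \(H=G-\tilde G\). Since \(g\) vanishes to third order, \(\|d\|_{H^4}\lesssim s^{-1}\|y\|_{H^5}\). From \eqref{G},
\[
H+\lambda d=\lambda\kappa Kd+2\lambda K(wH)+2\lambda K(y\tilde G)-\kappa'Ky-K\mathcal R .
\]
We use \(\|K\|_{H^4\to H^5}\lesssim s^{\frac12}\) in the first three terms, and \(\|K\|_{H^5\to H^5}\leq\kappa^{-1}\) in the fourth. The second term is then \(O(\lambda\|H\|_{H^4})\) and can be absorbed. We obtain
\[
\|H+\lambda d\|_{H^5}\leq(\tfrac12+C\lambda)s^{-1}\|y\|_{H^5}+Cs^{-2}\log^Cs .
\]

The equation for \(y\) is
\[
y_t+y_{xxx}=-N'(w)y_x-(N'(w)-N'(\tilde w))\tilde w_x-\lambda d+(H+\lambda d).
\]
We pair it with \(y\) in \(H^5\). By \eqref{comm}, the first two terms contribute \(O(\lambda s^{-1}\|y\|_{H^5}^2)\).

So does the third. Only \(\int\partial_x^5y\,\partial_x^5d\) needs comment. By \eqref{zy}, \(\partial_x^5y-\partial_x^4z\) is \(O(\|y\|_{H^5})\) in \(H^1\), and for this part we integrate by parts once. To \(\int\partial_x^4z\,\partial_x^5d\) we apply \eqref{comm} with \(k=4\), after writing \(d_x=g'(u)z_x+(g'(u)-g'(U))U_x\).

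For small \(\lambda\) it follows that
\[
\frac d{dt}\|y\|_{H^5}\leq\frac3{4s}\|y\|_{H^5}+Cs^{-2}\log^Cs .
\]
As \(y(-n)=0\), this gives \(\|y\|_{H^5}\lesssim s^{-1}\log^Cs\), uniformly in \(n\). The bootstrap closes if \(s_0\) is large.

\emph{C. The limit.} The solutions just constructed satisfy \eqref{diff} on \([-n,-s_0]\). A subsequence converges locally, as \(n\to\infty\), to a solution that satisfies \eqref{diff}. By uniqueness in \(L^\infty_{\mathrm{loc}}H^4\), it is the restriction of a solution \(u\in C(\R;H^4)\).

Letting \(t\to-\infty\), we see that its mass is \(\|a\|_{L^2}^2\) and its energy is \(\frac12\|a'\|_{L^2}^2\). Hence \(\|u_x\|_{L^2}^2\leq\|a'\|_{L^2}^2+C\lambda\) for all \(t\). By \eqref{adm}, \(\|u\|_{L^\infty}^2\leq\|u\|_{L^2}\|u_x\|_{L^2}\leq\delta^2\) for small \(\lambda\).
\end{proof}

The main term in \eqref{past} is \(2\Re(A_1e^{i\Theta})\). So Proposition \ref{wave} proves Part I of Theorem \ref{main}.

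\subsection{Decay to the right and the mean}

\begin{lem}\label{right}
The solution \(u\) satisfies \eqref{tail}, and
\begin{equation}\label{mean0}
\int\phi\,u(t_*)\,dx=-\lambda\|V\|_{L^2}^2+O(\lambda^4).
\end{equation}
\end{lem}

\begin{proof}
Choose \(0<c\leq\frac18\) so that \(U(-cR)\) is supported in \(\{x\leq R/4\}\). Suppose that \(cR\geq\max\{|t|,s_0\}\). We apply \eqref{kato} on \([-cR,t]\), with the weight centered at \(R\) at time \(t\). At time \(-cR\) the center is at least \(R/2\). So \eqref{diff} gives
\begin{equation}\label{L2tail}
\|u(t)\|_{L^2(x>R)}\lesssim\|(u-U)(-cR)\|_{L^2}+e^{-R/8}\lesssim R^{-1}\log^CR .
\end{equation}
Interpolation with the \(H^4\) norm gives \eqref{tail}. Dyadic summation gives \(\|u(t)\|_{L^1(x>R)}\lesssim R^{-\frac12}\log^CR\). In particular, \eqref{meanlaw} holds with \(\psi=\phi\).

Let \(t_0=-\lambda^{-10}\). We use \eqref{diff} for \(-L\leq x\leq|t_0|/c\), and the \(L^1\) bound further to the right. With \eqref{means}, this gives
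\[
\int\phi\,u(t_0)\,dx=-\lambda\|V\|_{L^2}^2+O(\lambda^5\ell^C).
\]
On the support of \(\phi'\) we have \(U=0\). So by \eqref{meanlaw} and \eqref{diff},
\[
\Big|\frac d{dt}\int\phi u\Big|\lesssim\big(L^{-\frac52}s^{-1}+\lambda L^{-1}s^{-2}\big)\log^Cs .
\]
Integrating over \([t_0,t_*]\) proves \eqref{mean0}.
\end{proof}

\section{The emitted long wave}\label{s:emit}

In this section \(\kappa=\lambda^{\frac74}\) is constant, so that \([w]=\lambda^{\frac18}\|w\|_{L^2}\). We write \(u=M(w)\) and \(y=w-V\).

\subsection{Initial bounds}

\begin{lem}\label{init}
At time \(t_*\) we have \(u=M(w)\) with
\[
\|y\|_{H^4}\lesssim\lambda\ell,\qquad\int\phi\,(u+\lambda w^2)\,dx=o(\lambda^2).
\]
\end{lem}

\begin{proof}
Here \(s=\lambda^{-2}\), so \(s^{-1}\leq\kappa\leq s^{-\frac12}=\lambda\). Write
\[
u-M(W)=(u-U)+(U-W_x+\lambda W^2)-\kappa W .
\]
Comparing Fourier multipliers and using \eqref{diff},
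\[
\|K_\kappa(u-U)\|_{L^2}\leq\lambda\kappa^{-1}\|K_\lambda(u-U)\|_{L^2}\lesssim\lambda^{\frac54}\ell^C .
\]
By \eqref{osc} and \eqref{UW}, the other two terms contribute \(O(\lambda^2\ell^C)\) and \(O(\kappa\ell^C)\). So Lemma \ref{gardner} gives \(u=M(w)\) with
\[
\|w-W\|_{L^2}\lesssim\lambda^{\frac54}\ell^C .
\]
The first claim follows from \eqref{Uv} and \(y_x=u-v-\kappa w+\lambda w^2\). Since \(\phi=1\) on the support of \(W\), the second follows from \eqref{means} and \eqref{mean0}.
\end{proof}

\subsection{Energy estimates}

\begin{propn}\label{middle}
Let \(Y=\lambda^{\frac{19}{20}}\). On \([t_*,T]\) we have \(u=M(w)\) with
\begin{equation}\label{boot}
\|y\|_{L^\infty_tH^4}\leq1,\qquad\|y\|_{L^\infty_tH^2}+\|y\|_{L^6_tW^{2,\infty}}\leq Y .
\end{equation}
Further,
\begin{equation}\label{int}
\|w\|_{L^1_tW^{2,\infty}}\lesssim\lambda^{-\frac74},\qquad\|g(u)\|_{L^1_tH^2}\lesssim\ell,\qquad\|G\|_{L^2}\lesssim\lambda\|g(u)\|_{L^2}.
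\end{equation}
\end{propn}

\begin{proof}
We assume \eqref{boot} on a subinterval \([t_*,t_1]\) and improve it. Since \([w]\lesssim\lambda^{\frac18}\), Lemma \ref{gardner} allows us to continue \(w\) past \(t_1\). By H\"older's inequality in time,
\begin{equation}\label{hold}
\int\|w\|_{W^{2,\infty}}dt\lesssim T^{\frac12}+YT^{\frac56}\lesssim\lambda^{-\frac74},\qquad\int\|w\|_{W^{2,\infty}}^2+\|y\|_{W^{2,\infty}}^2\,dt\lesssim\ell+Y^2T^{\frac23}\lesssim\lambda^{-\frac14}.
\end{equation}

Now \eqref{G} reads
\begin{equation}\label{G2}
G=-\lambda g(u)+\lambda\kappa Kg(u)+2\lambda K(wG).
\end{equation}
We have \(\|\lambda K(wG)\|_{L^2}\lesssim\lambda^{\frac18}\|G\|_{L^2}\), and \(\|\partial_xK(wG)\|_{H^j}\lesssim\|G\|_{H^j}\) for \(j\leq3\). Hence
\begin{equation}\label{Gbd}
\|G\|_{H^j}+\|G+\lambda g(u)\|_{H^{j+1}}\lesssim\lambda\|g(u)\|_{H^j},\qquad0\leq j\leq3 .
\end{equation}

\emph{A. The \(H^4\) bound.} The usual product and commutator estimates give
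\[
\|g(u)\|_{H^3}+\Big|\int\partial_x^3u\,\partial_x^4g(u)\Big|\lesssim\|u\|_{W^{1,\infty}}^2\lesssim\|w\|_{W^{2,\infty}}^2 .
\]
Also \(\partial_x^4w-\partial_x^3u\) is bounded in \(H^1\). Pairing \(w_t+w_{xxx}=-(N(w))_x+G\) with \(w\) in \(H^4\), we obtain
\[
\frac d{dt}\|w\|_{H^4}^2\lesssim\lambda\kappa\|w\|_{W^{2,\infty}}+\lambda\|w\|_{W^{2,\infty}}^2 .
\]
The same bound holds for \(|\frac d{dt}\langle w,V\rangle_{H^4}|\), since \(V\) solves the Airy equation and all derivatives can be placed on it. By \eqref{hold} and Lemma \ref{init}, \(\|y\|_{H^4}^2\lesssim\lambda^{\frac34}\).

\emph{B. The Strichartz bound.} Let \(\alpha=\sum_{j\leq3}|\partial_x^jV|\) and \(\eta=\sum_{j\leq2}|\partial_x^jy|\). For \(j\leq2\) we have pointwise
\[
|\partial_x^jg(u)|+|\partial_x^{j+1}(w^3)|\lesssim\alpha^3+\eta^3+(\alpha^2+\eta^2)|\partial_x^3y| .
\]
By interpolation, \(\|y\|_{H^3}\lesssim Y^{\frac12}\). Therefore
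\[
\int\|g(u)\|_{H^2}+\|(w^3)_x\|_{H^2}\,dt\lesssim\int\langle t\rangle^{-1}+Y^{\frac12}\|y\|_{W^{2,\infty}}^2\,dt\lesssim\ell .
\]
Also \(\lambda\kappa\|(w^2)_x\|_{L^1_tH^2}\lesssim\lambda\kappa\lambda^{-\frac74}=\lambda\). Thus \(\|y_t+y_{xxx}\|_{L^1_tH^2}\lesssim\lambda\ell\). By \eqref{str} and Duhamel's formula, the second quantity in \eqref{boot} is \(O(\lambda\ell)\). This closes the bootstrap, and \eqref{int} has been proved along the way.
\end{proof}

\subsection{Evolution of the mean}
We now prove Part II of Theorem \ref{main}. Consider
\[
\M(t)=\int\phi\,(u+\lambda w^2)\,dx,
\]
in which the term \(\lambda w^2\) compensates the depression carried by the radiation. The equation for \(w\) gives
\[
\frac d{dt}\int\phi w^2=\int\phi'''w^2-\phi'(3w_x^2-4\lambda\kappa w^3+3\lambda^2w^4)+2\phi wG .
\]
We combine this with \eqref{meanlaw} and the identity \(u^2-w_x^2=(\kappa w^2-\frac23\lambda w^3)_x+(\kappa w-\lambda w^2)^2\). The leading fluxes cancel, and
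\[
\dot\M=2\lambda\int\phi wG+\lambda\int\phi'\big(g(u)+3\kappa^2w^2-2\lambda\kappa w^3\big)-\lambda\int\phi''(3\kappa w^2-2\lambda w^3)+\int\phi'''(u+\lambda w^2).
\]
Note that \(\|g(u)\|_{L^1}\lesssim\|w\|_{W^{1,\infty}}\). By \eqref{int}, the integral over \([t_*,T]\) of the last three terms is bounded by a multiple of
\[
\lambda L^{-1}\lambda^{-\frac74}+\lambda^2\kappa L^{-1}T+\lambda^2L^{-2}T+L^{-\frac52}T=o(\lambda^2).
\]

Into the first term we substitute \eqref{G2}. Writing
\[
\phi w=\phi y+(\phi\,\partial_x^{-1}V)_x-\phi'\partial_x^{-1}V,
\]
we find \(|\kappa\int\phi w\,Kg(u)|\lesssim(Y+\kappa+L^{-1})\|g(u)\|_{L^2}\). The last term of \eqref{G2} is \(O(\lambda^{\frac98}\|g(u)\|_{L^2})\) in \(L^2\). By \eqref{int} and Lemma \ref{init},
\[
\M(T)=-2\lambda^2\int_{t_*}^T\!\!\int\phi\,w\,g(u)\,dx\,dt+o(\lambda^2).
\]

Next we replace \(wg(u)\) by \(Vg(v)\). The function \(\zeta=u-v=y_x+\kappa w-\lambda w^2\) satisfies \(\|\zeta\|_{L^2}\lesssim Y\) and \(\|\zeta\|_{L^\infty}\lesssim\|y\|_{W^{1,\infty}}+\lambda\langle t\rangle^{-\frac12}\). Moreover
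\[
|wg(u)-Vg(v)|\lesssim|y||g(u)|+|V|v^2|\zeta|+|V||\zeta|^3 .
\]
The space-time integral of the right-hand side is \(O(Y\ell+Y^3T^{\frac13})=o(1)\).

The cubic part of \(g\) does not contribute. Indeed,
\[
12Vv^3=-(V^4)_t+(6V^2v^2-4V^3v_x)_x,
\]
so \(\int_{t_*}^T\!\int\phi Vv^3=O(|t_*|^{-1}+L^{-1}\ell)\). To \(Vh(v)\) we apply dominated convergence. Therefore
\[
\M(T)=\lambda^2(\I(a)+o(1)).
\]

Finally, since \(T/L\to\infty\), the cone containing \(V(T)\) lies to the left of the support of \(\phi\). Hence \(\lambda\int\phi w^2(T)\lesssim\lambda Y^2=o(\lambda^2)\), and
\[
\int\phi\,u(T)\,dx=\lambda^2(\I(a)+o(1)).
\]
In the original variables this is \eqref{emit}, because \(\eps^3T=\eps^{-\frac{17}5}\) and \(\eps L=\eps^{-\frac{26}5}\).

\subsection{Proof of Part III}
We apply Theorem \ref{crit} to the solution of \eqref{gkdv}, starting at time \(\eps^{-\frac{17}5}\), with \(L_0=\eps^{-\frac{26}5}\). The condition \eqref{tail} holds by Lemma \ref{right}. By \eqref{emit},
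\[
L_0\int\varphi(x/L_0)u\,dx=\eps^{-\frac15}(\I(a)+o(1)).
\]
If \(\I(a)>0\), this exceeds \(C_0\) for small \(\eps\). So Theorem \ref{main} follows from Theorem \ref{crit}.

\section{Non-decay}\label{s:future}

In this section we prove Theorem \ref{crit}. From now on \(u\) solves \eqref{gkdv}, \(e=\frac12u_x^2-F(u)\) is its energy density, and the letters \(L,Y\) are free parameters.

\subsection{Positivity of the energy flux}
In the next lemma it is essential that \(\frac{13}{50}>\frac14\). Fractional powers of \(p\) are defined using the real cube root.

\begin{lem}\label{cert}
Define
\[
P(q,p)=\begin{cases}-\frac34p^{\frac73}+\frac45qp^{\frac53}-\frac35q^2p,&q\leq p^{\frac23},\\[3pt]-\frac3{10}q^2p-\frac14q^{-1}p^3,&q>p^{\frac23}.\end{cases}
\]
Then \(P\) is locally Lipschitz and \(|P|\lesssim|p|^{\frac73}+q^2|p|\). For every \(q\in C^2(\R)\),
\[
(q''+q^2)^2-\tfrac{13}{50}q^4+\big(P(q,q')\big)'\geq0\quad\text{a.e.}
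\]
\end{lem}

\begin{proof}
Both formulas equal \(-\frac{11}{20}p^{\frac73}\) on the curve \(q=p^{\frac23}\). Their gradients are locally bounded on the respective regions and tend to zero at the origin. So \(P\) is locally Lipschitz, and the bound on \(|P|\) is clear. At almost every \(x\) for which \((q,q')\) lies on the curve, we may differentiate using the first formula.

Put \(p=q'\) and \(r=q''+q^2\). Then \((P(q,q'))'=P_qp+P_p(r-q^2)\), and \(r^2+P_pr\geq-\frac14P_p^2\). It therefore suffices to show that
\[
P_qp-P_pq^2-\tfrac14P_p^2-\tfrac{13}{50}q^4\geq0 .
\]
By continuity in each region we may assume \(p\neq0\). Write \(P=-p^{\frac73}\sigma(\tau)\) with \(\tau=qp^{-\frac23}\). After division by \(p^{\frac83}\), the left-hand side becomes
\[
Q(\tau)=-\sigma'+m\tau^2-\tfrac14m^2-\tfrac{13}{50}\tau^4,\qquad m=\tfrac13(7\sigma-2\tau\sigma').
\]

For \(\tau>1\) we have \(\sigma=\frac3{10}\tau^2+\frac1{4\tau}\) and \(m=\frac3{10}\tau^2+\frac3{4\tau}\). This gives
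\[
Q=\tfrac7{400}\tau^4+\tfrac3{80}\tau+\tfrac7{64}\tau^{-2}>0 .
\]
For \(\tau\leq1\) we have \(\sigma=\frac34-\frac45\tau+\frac35\tau^2\) and \(m=\frac74-\frac43\tau+\frac35\tau^2\). This gives
\[
Q=\tfrac{11}{320}-\tfrac1{30}\tau+\tau^2\big(\tfrac{281}{360}-\tfrac{14}{15}\tau+\tfrac14\tau^2\big).
\]
The bracket is decreasing for \(\tau\leq1\) and equals \(\frac7{72}\) at \(\tau=1\). Hence \(Q\geq\frac{11}{320}-\frac1{30}\tau+\frac7{72}\tau^2\), which has negative discriminant.
\end{proof}

\begin{lem}\label{mono}
If \(\delta\) is small enough, there are \(c_1,C_1>0\), depending only on \(f\), with the following property. Let \(u\in C_tH^4\) solve \eqref{gkdv} with \(|u|\leq\delta\). Let \(X\in\R\), let \(L(t)>0\) satisfy \(0\leq L'\leq L^{-2}\), and put \(\psi=\Psi((x-X)/L)\). Then
\begin{equation}\label{emono}
\frac d{dt}\int\psi e\,dx\leq-c_1\int\psi_xu^4\,dx+C_1L^{-8}.
\end{equation}
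\end{lem}

\begin{proof}
With \(\mu=u_{xx}+f(u)\) we have \(e_t=(\frac12\mu^2-u_x\mu_x)_x\). Writing \(\omega=\psi_x\), we obtain
\[
\frac d{dt}\int\psi e=-\frac12\int\omega\mu(\mu+2u_{xx})-\int\omega_xu_x\mu+\int\psi_te .
\]
The flux is
\[
\mu(\mu+2u_{xx})=3(u_{xx}+2u^2)^2-3u^4+O\big(\delta(u_{xx}^2+u^4)\big).
\]
Lemma \ref{cert}, applied to \(q=2u\), gives
\[
(u_{xx}+2u^2)^2\geq\tfrac{26}{25}u^4-\tfrac14\big(P(2u,2u_x)\big)_x .
\]
We apply this to \(\frac{49}{50}\) of the square, and note that \(\frac{49}{50}\cdot\frac{26}{25}>1\). For small \(\delta\) it follows that
\[
\mu(\mu+2u_{xx})\geq c(u_{xx}^2+u^4)-\tfrac{147}{200}\big(P(2u,2u_x)\big)_x .
\]

Let \(r=(x-X)/L\) and \(D=\int\omega(u_{xx}^2+u^4)\). We have \(|\omega_x|\leq L^{-1}\omega\), \(|\psi_t|\leq L^{-2}|r|\omega\) and \(\int\omega(1+r^4)\,dx\lesssim1\). Thus
\begin{equation}\label{errs}
\frac d{dt}\int\psi e\leq-\frac c2D+C\int\omega\Big(L^{-1}\big(|u_x|^{\frac73}+u^2|u_x|+|u_xu_{xx}|\big)+L^{-2}|r|\big(u_x^2+|u|^3\big)\Big).
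\end{equation}
Integration by parts gives
\[
\int\omega|u_x|^{\frac83}\lesssim\int\omega|u|\big(|u_x|^{\frac23}|u_{xx}|+L^{-1}|u_x|^{\frac53}\big),
\]
so \(\int\omega|u_x|^{\frac83}\lesssim D+L^{-8}\) by Young's inequality.

Assign the weights \(1,2,3,4\) to \(L^{-1},u,u_x,u_{xx}\). Each monomial in the integral in \eqref{errs} has total weight \(8\) and contains a factor \(L^{-1}\). By Young's inequality, that integral is at most \(\theta D+C_\theta L^{-8}\) for any \(\theta>0\). This proves \eqref{emono}.
\end{proof}

We now distinguish two cases. Either
\begin{equation}\label{noneg}
\int\Psi\Big(\frac{x-X}L\Big)e(t,x)\,dx\geq-C_1L^{-5}\qquad\text{for all }t\geq0,\ X\in\R,\ L>0,
\end{equation}
or this fails somewhere. We show that failure implies \eqref{future}, and then that \eqref{noneg} contradicts the hypotheses of Theorem \ref{crit}. In the next two subsections constants may depend on \(u\).

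\subsection{Negative energy persists and moves to the right}
Suppose that \eqref{noneg} fails at \((t_1,X,L_1)\). We apply Lemma \ref{mono} with \(L(t)=(L_1^3+t-t_1)^{\frac13}\). Since \(\int_{t_1}^\infty L^{-8}dt=\frac35L_1^{-5}\), we obtain \(\int\psi e\leq-\frac25C_1L_1^{-5}\) for all \(t\geq t_1\). As \(e\geq-2u_+^3\),
\begin{equation}\label{persist}
\int\psi u_+^3\,dx\gtrsim1,\qquad t\geq t_1 .
\end{equation}

Let \(\tau\) be a large time, and set
\[
\Omega(x)=\int_{-\tau^{1/2}}^{8\tau}\Psi\big(\tau^{-\frac13}(x-Y)\big)\,dY .
\]
Then \(0\leq\Omega\lesssim\min\{\tau,x_++\tau^{\frac12}\}\) and \(0\leq\Omega'\leq1\). Also \(\Omega'\geq\frac12\) on \(J=[-\frac12\tau^{\frac12},4\tau]\).

Uniformly for \(t\in[t_1,\tau]\), the weight \(\psi\) is \(o(1)\) to the left of \(J\) as \(\tau\to\infty\). By \eqref{kato}, the mass to the right of \(J\) is \(o(1)\). So \eqref{persist} gives \(\int\Omega'|u|^3\gtrsim1\). By the Cauchy-Schwarz inequality and conservation of mass, \(\int\Omega'u^4\gtrsim1\).

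We integrate \eqref{emono}, with center \(Y\) and constant \(L=\tau^{\frac13}\), in \(Y\) and \(t\). This gives
\[
\int\Omega e(\tau)\leq\int\Omega e(t_1)-c(\tau-t_1)+C\tau^{-\frac23}.
\]
The first term on the right is \(o(\tau)\) by dominated convergence. Hence \(\int\Omega u_+^3(\tau)\gtrsim\tau\) for all large \(\tau\). The region \(x\leq b\tau\) contributes \(O(b\tau+\tau^{\frac12})\). Taking \(b\) small proves \eqref{future}.

\subsection{Without negative energy the solution stays small on the right}
Now assume \eqref{noneg}. We claim that
\begin{equation}\label{L1}
\|u(t)\|_{L^1(x\geq t^{2/5})}\to0\qquad\text{as }t\to+\infty .
\end{equation}

Let \(t\) be large, \(Y\gtrsim t^{\frac25}\) and \(L=Y^{\frac45}\). We integrate \eqref{emono} over \([0,t]\) with \(X=Y\). Using \eqref{tail} at time \(0\) and \eqref{noneg} at time \(t\), we obtain
\[
\frac1L\int_0^t\!\!\int_{|x-Y|\leq L}u^4\lesssim Y^{-\frac43}+L^{-5}+tL^{-8}\lesssim Y^{-\frac43}.
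\]
Covering a half-line by such intervals gives
\begin{equation}\label{L4}
\int_0^t\!\!\int_{x\geq R}u^4\lesssim R^{-\frac13},\qquad R\gtrsim t^{\frac25}.
\end{equation}

Next let \(R\gtrsim t^{\frac25}\) and \(L=R^{\frac45}\). For \(0\leq t'\leq t\) put \(X(t')=2R+L^{-2}t'\), which lies in \([2R,3R]\). We use \eqref{masslaw} with the weight
\[
\theta(t',x)=\int_{-\infty}^x\Psi\Big(\frac{x'-X(t')}L\Big)\,dx' .
\]
Its linear growth is allowed by \eqref{tail}. We have \(\theta_{t'}+\theta_{xxx}\leq0\), and the mass flux is
\[
3u_x^2-2(uf(u)-F(u))=4e+u_x^2+O(u^4).
\]
So \eqref{noneg} gives
\[
\frac d{dt'}\int\theta u^2\leq4C_1L^{-5}+C\int\theta_xu^4 .
\]
For \(x\leq R\), both \(\theta\) and \(\theta_x\) are \(O(R^{-N})\) for every \(N\). By \eqref{tail} and \eqref{L4},
\[
R\,\|u(t)\|_{L^2(x\geq4R)}^2\lesssim\int\theta u^2(t)\lesssim R^{-\frac13}+tL^{-5}\lesssim R^{-\frac13}.
\]
Dyadic summation gives \(\|u(t)\|_{L^1(x\geq4R)}\lesssim R^{-\frac16}\). This proves \eqref{L1}.

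\subsection{A positive mean moves to the right}
Let
\[
L(t)=L_0(1+L_0^{-3}t)^{\frac37},\qquad X(t)=2(L(t)-L_0),\qquad r=\frac{x-X}L .
\]
By \eqref{tail} we may use \eqref{meanlaw} with the weight \(\varphi(r)\). Since \(f(u)\geq2u^2\) and \(|\varphi'''|^2\lesssim\varphi'\), completing the square gives
\[
\frac d{dt}\int\varphi(r)u=\int\frac{\varphi'(r)}L\big(f(u)-(X'+rL')u\big)+\frac{\varphi'''(r)}{L^3}u\,dx\geq-C\big((L')^2+L^{-4}\big).
\]
The integral of the right-hand side over \([0,\infty)\) is \(-C_2L_0^{-1}\), where \(C_2\) depends only on \(\varphi\). Take \(C_0=C_2+1\). Then \(\int\varphi(r)u\geq L_0^{-1}\) for all \(t\geq0\).

The weight \(\varphi(r)\) is supported in \(\{x\geq L(t)-2L_0\}\). For large \(t\) this set lies in \(\{x\geq t^{\frac25}\}\), which contradicts \eqref{L1}. Hence \eqref{noneg} fails, and Theorem \ref{crit} is proved.

\section{The five-wave functional}\label{s:five}

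In this section we prove Theorem \ref{fivewave}.

\begin{lem}\label{forms}
Neither \(\iint v^5\) nor \(\iint Vv^4\) vanishes for all \(a\in\D\).
\end{lem}

\begin{proof}
If one of them did, the associated symmetric five-linear form would vanish on the complexification of \(\D\). Up to nonzero constants, the two forms are
\[
\int m(\xi)\prod_{j=1}^5\hat a_j(\xi_j)\;\delta_0\Big(\sum\xi_j\Big)\,\delta_0\Big(\sum\xi_j^3\Big)\,d\xi,\qquad m=1\quad\text{or}\quad m=\sum\xi_j^{-1},
\]
where \(\delta_0\) is the Dirac mass. The point \((1,5,-7,-8,9)\) satisfies both constraints. Their gradients are independent there, and \(\sum\xi_j^{-1}>0\). If the \(\hat a_j\) are narrow nonnegative bumps centered at its coordinates, both integrals are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fivewave}]
Reflecting \(a\) replaces \(v(t,x)\) by \(v(-t,-x)\) and \(V(t,x)\) by \(-V(-t,-x)\). So it changes the sign of \(\I\). For the second claim it therefore suffices to assume that \(\I=0\) on the set \eqref{adm}, and to show that \(h=0\) near the origin.

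Fix \(a\neq0\) satisfying \eqref{adm}, a point \((t_0,x_0)\), and a free wave \(v_1\) with data in \(\D\) such that \(\iint v_1^5\neq0\). Put
\[
v_\eta(t,x)=v_1\big(\eta^{-3}(t-t_0),\eta^{-1}(x-x_0)\big),\qquad V_\eta=\partial_x^{-1}v_\eta .
\]
For fixed \(\eta\) and small \(\theta\) we have \(\I(a+\theta v_\eta(0))=0\). Differentiating five times at \(\theta=0\),
\[
\iint Vh^{(5)}(v)v_\eta^5+5V_\eta h^{(4)}(v)v_\eta^4\,dx\,dt=0 .
\]
The second term is \(O(\eta^5)\). We divide by \(\eta^4\) and let \(\eta\to0\). By dominated convergence, \(Vh^{(5)}(v)=0\) at \((t_0,x_0)\).

The function \(V\) is real analytic and not identically zero, so \(h^{(5)}=0\) on the range of \(v\). This range is a neighborhood of \(0\), because \(a\neq0\) has mean zero. Thus \(h(u)=\gamma u^4\) near \(0\). Evaluating \(\I\) on small multiples of a profile with \(\iint Vv^4\neq0\), we find \(\gamma=0\).

Finally, let \(f\) be real analytic, and let \(a,a_1\) satisfy \eqref{adm} with \(\I(a_1)\neq0\). The part of their span where \eqref{adm} holds is open and star-shaped, and \(\I\) is real analytic there. Its zero set therefore has empty interior. So \(a\) is a limit of profiles with \(\I\neq0\).
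\end{proof}

\end{document}
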